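\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\FP}{FP}

\begin{document}


\title[Groups with no Thompson subgroups]
{Groups of piecewise linear homeomorphisms with no Thompson subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brin and Sapir have conjectured that a group of piecewise linear homeomorphisms of the interval is elementary amenable unless it contains Thompson's group $F$. We settle the finitely presented case: such a group is either abelian or contains $F$, and type $\FP_2$ is enough for this. We also prove the conjecture for every group generated by a finite geometrically fast set. We do not settle the conjecture in general.
\end{abstract}

\maketitle

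\section{Introduction}

Let $\mathcal P$ be the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints. Thompson's group $F$ consists of those elements whose breakpoints are dyadic and whose slopes are powers of $2$; see \cite{CFP}. Brin and Squier \cite{BS} showed that $\mathcal P$ has no nonabelian free subgroup, and $F$ is expected to take the place of the free group in a Tits alternative for $\mathcal P$.

\begin{Conj}[Brin \cite{BrinEA}, Sapir \cite{Sapir}] \label{Cmain}
A subgroup of $\mathcal P$ is elementary amenable or contains a copy of $F$.
\end{Conj}

Brin \cite{BrinU} found a dynamical condition which forces a subgroup to contain $F$, and Bleak \cite{Bleak} described the solvable subgroups. Beyond these the groups without $F$ become very complicated. Bleak, Brin and Moore \cite{BBM} constructed finitely generated elementary amenable subgroups of $F$ of class $\alpha+2$ for every ordinal $\alpha<\varepsilon_0$. None of their nonabelian examples is finitely presented, and one is led to the question of whether every finitely presented subgroup of $F$ is abelian or contains $F$. To our knowledge this has remained open. (Finiteness properties of the special class of closed subgroups of $F$ are studied in \cite{Golan}.) We shall answer it for the whole of $\mathcal P$. Recall that finitely presented groups are of type $\FP_2$.

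\begin{Thm} \label{Tfp}
A subgroup of $\mathcal P$ of type $\FP_2$ is abelian or contains a copy of $F$.
\end{Thm}

What we actually prove is Theorem \ref{Tmain}, which gives the same conclusion for the image in $\mathcal P$ of any group of type $\FP_2$ without nonabelian free subgroups. In Section \ref{Scircle} we deduce a result on the circle.

\begin{Cor} \label{Ccircle}
Let $G$ be a group of orientation preserving piecewise linear homeomorphisms of $S^1$, and suppose $G$ is of type $\FP_2$. Then $G$ is virtually abelian, or contains $F$, or contains a nonabelian free group.
\end{Cor}

Our second theorem concerns the \emph{geometrically fast} generating sets of Bleak, Brin, Kassabov, Moore and Zaremsky \cite{BBKMZ}. These are the sets which satisfy a ping-pong condition, recalled in Section \ref{Sfast}. For instance if finitely many elements of $\mathcal P$ are given and no two of them have bumps with a common end, then their $N$th powers are geometrically fast for all large $N$. The groups of \cite{BBM} are generated by fast sets of a special shape. We need no assumption on the shape.

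\begin{Thm} \label{Tfast}
Let $X$ be a finite geometrically fast set of increasing homeomorphisms of $[0,1]$, each with finitely many bumps. Then $\langle X\rangle$ is elementary amenable or contains a copy of $F$.
\end{Thm}

Our proof of Theorem \ref{Tfp} has features in common with the method which Linnell \cite[\S4]{Linnell} used to prove that certain left ordered groups are locally indicable. There one works on one orbital at a time. The commutator subgroup is an ascending union of finitely generated subgroups of compact support, conjugation pushes these supports towards the ends of the orbital (an observation which goes back to \cite{BS}), and finite generation is played off against the ascending union. Here the kernel of the slope at one end plays a similar role. The splitting theorem of Bieri and Strebel \cite{BiS} was applied to the slope characters of piecewise linear groups already in \cite{BNS}. The new step for Theorem \ref{Tfp} is Lemma \ref{Lascend}. For Theorem \ref{Tfast}, we use an adaptation of Tait's reducibility method \cite{Tait} from proof theory.

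\section{Notation, Terminology and Assumed Results}

Maps are written on the left. For $G\leqslant\mathcal P$, the set of points moved by $G$ is $\supp G$, and its components are the \emph{orbitals} of $G$. Every orbit in an orbital accumulates at both ends of that orbital. A finitely generated group has only finitely many orbitals, and embeds in the product of its restrictions to them. A \emph{bump} of a homeomorphism $g$ is its restriction to a component of its support, extended by the identity. We shall use the same word for the component.

We write $g'(x^+)$ and $g'(x^-)$ for the one-sided derivatives. We say $g$ is \emph{trivial at $x^+$} if it is the identity on some interval $[x,x+\epsilon]$, and similarly for $x^-$. On the stabilizer of $x$ the map $g\mapsto\log g'(x^+)$ is a homomorphism, whose kernel consists of the elements trivial at $x^+$. The fixed set of an element of $\mathcal P$ is a finite union of points and closed intervals.

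Following \cite{Bleak}, we call $G\leqslant\mathcal P$ \emph{balanced} if for each subgroup $H$ of $G$ and each orbital $(a,b)$ of $H$, an element of $H$ is trivial at $a^+$ exactly when it is trivial at $b^-$. This property passes to subgroups, and to restrictions to invariant intervals. We shall assume the following two results.

\begin{Thm}[Brin \cite{BrinU}] \label{Tbrin}
A subgroup of $\mathcal P$ which is not balanced contains a copy of $F$.
\end{Thm}

\begin{Lem} \label{Lhnn}
Let $\Gamma$ be a group of type $\FP_2$ with no nonabelian free subgroup, and let $N\lhd\Gamma$ with $\Gamma/N\cong\mathbb Z$. Then there exist $t\in\Gamma$ and a finitely generated $H\leqslant N$ such that $\Gamma=N\langle t\rangle$, $t^{-1}Ht\subseteq H$ and $N=\bigcup_{n\ge0}t^nHt^{-n}$.
\end{Lem}
\begin{proof}
By \cite[Theorem A]{BiS}, $\Gamma$ is an HNN extension of a finitely generated subgroup $H$ of $N$, with a stable letter $t$ which generates $\Gamma/N$. If both associated subgroups were proper in $H$, then $\Gamma$ would have a nonabelian free subgroup. So one of them is $H$, and the result follows after replacing $t$ with $t^{-1}$ if necessary.
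\end{proof}

\section{Balanced Groups}

The first lemma is essentially known; compare Bleak's controllers \cite{Bleak}. We include a proof.

\begin{Lem} \label{Lslopes}
Let $f,g$ be elements of a balanced group which fix $a\in[0,1)$. Then $\log f'(a^+)$ and $\log g'(a^+)$ are linearly dependent over $\mathbb Q$.
\end{Lem}
\begin{proof}
Suppose not. Passing to inverses, we may assume that both slopes exceed $1$. The group $H=\langle f,g\rangle$ has an orbital $(a,b)$, and we restrict $H$ to it. Choose $\delta>0$ so that $f$ and $g^{-1}$ are affine on $[a,a+2\delta]$. There are elements $\gamma=f^ig^{-j}$ with $i,j\ge0$ whose slope $s=\gamma'(a^+)$ lies in $(1,2)$ and is as close to $1$ as we please. Each such $\gamma$ is affine on $[a,a+\delta]$.

First suppose $H$ is nonabelian, and let $h\ne1$ be a commutator. Then $h$ is trivial at $a^+$ and $b^-$, so after conjugating we may assume that its support has closure in $(a,a+\delta)$. Let $c=\inf\supp h$, and let $d$ be the least point above $c$ such that $h$ is trivial at $d^+$. Thus $h$ has finitely many fixed points in $[c,d]$. If $s$ is close enough to $1$, then $\gamma h\gamma^{-1}$ moves every fixed point of $h$ in $(c,d]$ and every point of $[d,\gamma d)$, while $h$ is the identity near $\gamma d$. Both elements fix $c$ and $\gamma d$. Therefore $(c,\gamma d)$ is an orbital of $\langle h,\gamma h\gamma^{-1}\rangle$, and $h$ is trivial at its right end but not at its left end. This contradicts the hypothesis.

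Now suppose $H$ is abelian. The boundary in $(a,b)$ of the fixed set of an element is finite and $H$-invariant, so it is empty. Hence $fx>x$ and $\gamma x>x$ for all $x\in(a,b)$. Fix $z\in(a,a+\delta)$, and choose $N$ so that $f$ is affine on $[f^Nz,b]$. If $s$ is close enough to $1$, then $f^N$ has the same right derivative at $z$ and $\gamma z$, and so does $f^m$ for every $m\ge N$. Differentiating $\gamma f^m=f^m\gamma$ at $z$, we find that $\gamma$ has right derivative $s$ at $f^mz$ for all $m\ge N$. Thus $\gamma'(b^-)=s>1$, which is impossible since $\gamma x>x$ on $(a,b)$.
\end{proof}

\begin{Lem} \label{Llocal}
Let $(a,b)$ be an orbital of the balanced group $G$. Suppose $t\in G$ is not trivial at $a^+$ and has a fixed point in $(a,b)$, and let $p$ be the least such point. If $u\in G$ is the identity near some point of the orbit $Gp$, then $u$ is trivial at $a^+$.
\end{Lem}
\begin{proof}
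After conjugating, we may assume that $u$ is the identity near $p$. Then $(a,p)$ is an orbital of $\langle t,u\rangle$ and $u$ is trivial at $p^-$, hence also at $a^+$.
\end{proof}

The next lemma is a standard use of the chain rule.

\begin{Lem} \label{Lkinks}
Let $H\leqslant\mathcal P$ be finitely generated. Then the points $y\in(0,1)$ such that $h'(y^-)\ne h'(y^+)$ for some $h\in H$ lie in finitely many $H$-orbits.
\end{Lem}
\begin{proof}
Let $S$ be a finite symmetric generating set and write $h=s_n\cdots s_1$ with $s_i\in S$. For some $i$, the point $s_{i-1}\cdots s_1y$ must be a breakpoint of $s_i$. The elements of $S$ have only finitely many breakpoints.
\end{proof}

\section{Proof of the Main Theorem}

\begin{Lem} \label{Lascend}
Let $(a,b)$ be an orbital of the balanced group $G$, and let $G_0$ be the normal subgroup of elements trivial at $a^+$. Suppose there exist $t\in G\setminus G_0$ and a finitely generated $H\leqslant G_0$ such that
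\[
G=G_0\langle t\rangle,\qquad t^{-1}Ht\subseteq H,\qquad
G_0=\bigcup_{n\ge0}t^nHt^{-n}.
\]
Then $G_0$ acts trivially on $(a,b)$.
\end{Lem}
\begin{proof}
Restrict $G$ to $(a,b)$ and suppose $G_0\ne1$, so $H\ne1$. Since $G$ is balanced and $H$ is finitely generated, the closed convex hull $[c,d]$ of $\supp H$ lies in $(a,b)$. We have $t^{-1}[c,d]\subseteq[c,d]$. The set $\supp G_0$ is $G$-invariant and therefore accumulates at $a$, so $t^nc\to a$ as $n\to\infty$. On the other hand $t^{-n}c$ increases to a limit $p\le d$. Thus $p$ is the least fixed point of $t$ in $(a,b)$.

Let $W$ be the closure of $Gp$ in $(a,b)$. As $t$ fixes $p$ and $G$ does not, $G_0$ moves $p$. The points of $W$ moved by $G_0$ form a nonempty $G$-invariant set, so some of them lie in $(a,p)$. Since $W\cap(a,p)$ is $t$-invariant, it follows that $H$ moves a point of $W\cap(a,p)$. Set
\[
x=\inf(W\cap\supp H).
\]
Then $x\in W$ and $a<x<p$. The group $H$ permutes $W$, preserves its order and fixes each of its points below $x$, so it fixes $x$ as well. Consequently $W\cap\supp H$ accumulates at $x$ from the right. This has two consequences: $Gp$ meets every interval $(x,x+\epsilon)$, and some generator $k$ of $H$ is not trivial at $x^+$.

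Let $y$ be the greatest point of $(a,x]$ such that $k$ is trivial at $y^-$. Then $k$ is not trivial at $y^+$, and $k$ has only finitely many fixed points in $[y,x]$. Because $k$ fixes $W\cap[y,x]$ pointwise, this set is finite.

The points $t^{-n}y$ for $n\ge0$ are distinct. The element $t^{-n}kt^n$ lies in $H$ and fixes $t^{-n}y$, where its left derivative is $1$ and its right derivative is not. By Lemma \ref{Lkinks} there exist $m\ne n$ and $h\in H$ with $ht^{-m}y=t^{-n}y$. Set $u=t^nht^{-m}$. Then $uy=y$ and
\[
\log u'(a^+)=(n-m)\log t'(a^+)\ne0.
\]
Now $u$ is an order preserving permutation of $W\cap[y,b)$, and $W\cap[y,x]$ is a finite initial segment of this set. Therefore $ux=x$.

Applying Lemma \ref{Lslopes} to $u$ and $k$ at the point $x$, we obtain integers $i\ne0$ and $j$ such that $v=u^ik^j$ is trivial at $x^+$. So $v$ is the identity near a point of $Gp$. But $\log v'(a^+)=i\log u'(a^+)\ne0$, contrary to Lemma \ref{Llocal}.
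\end{proof}

\begin{Thm} \label{Tmain}
Let $\Gamma$ be a group of type $\FP_2$ with no nonabelian free subgroup, and let $\rho\colon\Gamma\to\mathcal P$ be a homomorphism. Then $\rho(\Gamma)$ is abelian or contains a copy of $F$.
\end{Thm}
\begin{proof}
Suppose $G=\rho(\Gamma)$ does not contain $F$. Then $G$ is finitely generated, and it is balanced by Theorem \ref{Tbrin}. Let $(a,b)$ be an orbital of $G$ and let $G_0$ be the subgroup of elements trivial at $a^+$. Some generator of $G$ is not trivial at $a^+$, so $G/G_0$ is a nonzero finitely generated subgroup of $\mathbb R$. It is infinite cyclic by Lemma \ref{Lslopes}.

Apply Lemma \ref{Lhnn} with $N=\rho^{-1}(G_0)$. The images under $\rho$ of the resulting $t$ and $H$ satisfy the hypotheses of Lemma \ref{Lascend}, so $G_0$ acts trivially on $(a,b)$. Thus the restriction of $G$ to each orbital is cyclic, and $G$ is abelian.
\end{proof}

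Since $\mathcal P$ has no nonabelian free subgroup \cite{BS}, Theorem \ref{Tfp} is the case in which $\rho$ is an inclusion.

\section{Groups of homeomorphisms of the circle} \label{Scircle}

\begin{proof}[Proof of Corollary \ref{Ccircle}]
Suppose $G$ has no nonabelian free subgroup. By a theorem of Margulis \cite{Margulis}, $G$ preserves a probability measure $\mu$ on $S^1$. The rotation number is then a homomorphism $G\to\mathbb R/\mathbb Z$, and its kernel $K$ fixes the support of $\mu$ pointwise \cite[\S6]{Ghys}.

Denjoy's theorem holds for piecewise linear homeomorphisms \cite[Chapter VI]{Herman}, so an element with irrational rotation number has all its orbits dense. If $G$ has such an element, then $\mu$ has full support, $K=1$ and $G$ is abelian. Otherwise $G/K$ is a finitely generated abelian torsion group and so is finite. Then $K$ is of type $\FP_2$, and by cutting the circle at a fixed point we embed $K$ in $\mathcal P$. Now apply Theorem \ref{Tfp}.
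\end{proof}

\section{Fast generating sets} \label{Sfast}

To \emph{mark} a bump $\beta$ with support $(c,d)$ is to choose a point $m\in(c,d)$. Removing from $[c,d]$ the open interval between $m$ and $\beta m$ leaves two closed intervals, the \emph{feet} of $\beta$. The foot containing $m$ is the \emph{source} and the other is the \emph{destination}; for $\beta^{-1}$ these names are exchanged. We call the removed interval the \emph{middle} of $\beta$. Its images under the powers of $\beta$ are pairwise disjoint, and $\beta$ maps every point of $(c,d)$ outside the source into the destination.

A finite set of homeomorphisms with finitely many bumps is \emph{geometrically fast} if all the bumps can be marked so that the feet have pairwise disjoint interiors. By \cite[Theorem 1.1]{BBKMZ}, the isomorphism type of the group generated depends only on the following data: the order of the feet along the line, which feet are the source and destination of each bump, and which bumps belong to each generator. Any such data can be realized in $\mathcal P$ with the closed feet themselves disjoint.

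We therefore define a \emph{system} to be a finite subset of $\mathcal P$ with all its bumps marked and all the feet pairwise disjoint. A \emph{subsystem} is obtained by deleting some bumps from the generators, and discarding any generator which becomes trivial. We call a system $X$ \emph{good} if $\langle X\rangle$ is elementary amenable or is not balanced. In view of Theorem \ref{Tbrin}, we have to prove that every system is good. Note that $X$ is good provided its restriction to each orbital of $\langle X\rangle$ is good.

\begin{Lem} \label{Lblock}
Let $X$ be a system and $U$ an open interval. Suppose each bump of $X$ is contained in $U$ or has both feet disjoint from $U$. Let $X_U$ and $X^-$ be the subsystems formed by the bumps of the first and second kinds. If these are both good, then so is $X$.
\end{Lem}
\begin{proof}
We first use the ping-pong argument. We claim that each $g\in\langle X^-\rangle$ agrees on $U$ with a product $\beta_n\cdots\beta_1$ of bumps of $X^-$ and their inverses, where $n\ge0$ and $\beta_i\cdots\beta_1U$ lies in the destination of $\beta_i$ for each $i$. Suppose this holds for $g$, and apply one more generator or its inverse. The open interval $gU$ is $U$ or lies in a foot, so the new letter fixes it pointwise or acts on it through a single bump or inverse bump $\beta$. If $\beta=\beta_n^{-1}$ we cancel. Otherwise $gU$ misses the source of $\beta$ and is mapped into the destination. This proves the claim.

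It follows that each element of $\langle X^-\rangle$ fixes $U$ pointwise or moves it off itself. Hence $\langle X^-,X_U\rangle$ is the semidirect product of $\langle X^-\rangle$ with a direct sum of copies of $\langle X_U\rangle$, one for each translate of $U$. This group contains $\langle X\rangle$, which is therefore elementary amenable if $\langle X_U\rangle$ and $\langle X^-\rangle$ are.

It remains to show that these two groups are balanced when $\langle X\rangle$ is. A generator with a bump inside $U$ leaves $U$ invariant, so $\langle X_U\rangle$ is the restriction to $U$ of a subgroup of $\langle X\rangle$, and is balanced. Next let $g\mapsto g^-$ be the projection of $\langle X\rangle$ onto $\langle X^-\rangle$. The elements $g$ and $g^-$ permute the translates of $U$ in the same way, and agree outside finitely many of them. Let $(c,d)$ be an orbital of $H^-\leqslant\langle X^-\rangle$, and let $H$ be the preimage of $H^-$ in $\langle X\rangle$. A translate of $U$ which meets $(c,d)$ is not invariant under $H^-$, for otherwise it would be fixed pointwise. As $H^-$ fixes $c$ and $d$, the closure of such a translate lies in $(c,d)$. We deduce that $(c,d)$ is an orbital of $H$, and that each $h\in H$ agrees with $h^-$ near both ends of it. Thus $\langle X^-\rangle$ is balanced.
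\end{proof}

\begin{Lem} \label{Lzone}
Let $X$ be a system such that $\langle X\rangle$ is balanced and has a single orbital $(a,b)$. Let $t\in X$ have a bump $(a,p)$, and let $\Omega$ be a component of the interior of the fixed set of $t$ in $(a,b)$. Then there is an open interval $U$ which contains $\Omega$, does not contain $(a,p)$, and satisfies the condition on bumps in Lemma \ref{Lblock}.
\end{Lem}
\begin{proof}
Say that two open intervals \emph{cross} if they meet and neither contains the other. Let $\mathcal U$ consist of $\Omega$ and the bumps which can be joined to $\Omega$ by a chain of bumps in which consecutive terms cross. The union $U$ of $\mathcal U$ is an open interval.

If a bump crosses an interval, then one of its ends lies in that interval, so each point of the bump is carried into the interval by a power of the corresponding generator. Hence the orbit of every point of $U$ meets $\Omega$. Lemma \ref{Llocal} with $u=t$ now shows that $p\notin U$. Since $\Omega$ lies to the right of $p$, we see that $U$ does not contain $(a,p)$.

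Let $\beta$ be a bump which meets $U$ and is not contained in $U$. It crosses no member of $\mathcal U$ and is contained in none, so it contains one of them, and hence all of them. In particular $\beta$ is not a bump of $t$. As $t$ is nontrivial at both ends of $(a,b)$, the ends of $\Omega$ lie in feet of $t$. Thus each end of $U$ lies in a foot of $t$ or of a bump in $\mathcal U$. The feet of $\beta$ therefore avoid the ends of $U$. Each of them is connected and contains a point outside $U$, so it is disjoint from $U$.
\end{proof}

We now set up the induction. A \emph{piece} is a system together with finitely many pairwise disjoint closed intervals, called its \emph{runs}, such that each foot lies in a run and each run contains a foot. The \emph{size} of the piece is the number of runs. A \emph{subpiece} is obtained by passing to a subsystem and discarding the runs which no longer contain a foot. Two pieces are \emph{disjoint} if their runs are disjoint, in which case their union is a system.

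By recursion on size, we define a piece $A$ to be \emph{reducible} if it satisfies the following condition.
\begin{quote}
Let $A'$ be a subpiece of $A$, and let $B$ be a reducible piece which is disjoint from $A'$ and of smaller size than $A'$. If $\langle A'\cup B\rangle$ has a single orbital, and both ends of this orbital are ends of bumps of $A'$, then $A'\cup B$ is good.
\end{quote}
The empty piece is reducible. Subpieces of a reducible piece are reducible, and so are its conjugates under $\mathcal P$.

\begin{Lem} \label{Lunion}
If $A_1,\dots,A_n$ are pairwise disjoint reducible pieces, then $A_1\cup\dots\cup A_n$ is good.
\end{Lem}
\begin{proof}
We use induction on the sum of the sizes, the case of sum $0$ being clear. By passing to subpieces, we may assume that the group generated has a single orbital $(a,b)$. We may also assume that it is balanced. Some generator is nontrivial at $a^+$, and we number the pieces so that it belongs to $A_1$. The same generator is nontrivial at $b^-$. Thus $a$ and $b$ are ends of bumps of $A_1$, and lie in runs of $A_1$.

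Let $r$ be the size of $A_1$. The complement in $(a,b)$ of the runs of $A_1$ has at most $r-1$ components, and these contain all the runs of $A_2,\dots,A_n$. Make $A_2\cup\dots\cup A_n$ into a piece $R$ by taking as a run, in each component which contains any, the convex hull of the runs lying there. Then $R$ is disjoint from $A_1$ and has size at most $r-1$. Since $A_1$ is reducible, it will be sufficient to prove that $R$ is reducible.

Let $R'$ be a subpiece of $R$, and let $B$ be a reducible piece disjoint from $R'$ and of smaller size. Then $R'$ is the union of subpieces $A_2',\dots,A_n'$, whose runs lie inside those of $R'$. So $A_2',\dots,A_n',B$ are pairwise disjoint reducible pieces. The sum of their sizes is less than the original sum, because $B$ has size less than $r$. By induction $R'\cup B$ is good, as required.
\end{proof}

\begin{Lem} \label{Lsingle}
A piece $A$ with a single generator $t$ is reducible.
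\end{Lem}
\begin{proof}
By induction on the number of bumps of $t$, we may assume that the proper subpieces of $A$ are reducible. Let $B$ be a reducible piece disjoint from $A$ such that $G=\langle A\cup B\rangle$ has a single orbital $(a,b)$, whose ends are ends of bumps of $t$. We shall prove that $X=A\cup B$ is good, by a second induction on the number of bumps of $B$. We may assume that $G$ is balanced. The runs of $B$ avoid the feet of $t$, so each lies in the middle of a bump of $t$ or in an open interval fixed pointwise by $t$.

First suppose every run of $B$ lies in the middle of a bump of $t$. Then the pieces $t^jBt^{-j}$ for $j\in\mathbb Z$ are pairwise disjoint and reducible. By Lemma \ref{Lunion}, any finitely many of them form a good system. The group which they generate is balanced, being a subgroup of $G$, and so is elementary amenable. The normal closure of $B$ in $G$ is the directed union of these groups, and the quotient of $G$ by it is cyclic. Therefore $G$ is elementary amenable.

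Otherwise some component $\Omega$ of the interior of the fixed set of $t$ in $(a,b)$ contains a foot of $B$. Let $U$ be the interval given by Lemma \ref{Lzone}. It contains a bump of $B$ and does not contain the first bump of $t$. Thus $X_U$ is the union of a proper subpiece of $A$ and a subpiece of $B$, so is good by Lemma \ref{Lunion}. If $U$ contains a bump of $t$, then $X^-$ is good for the same reason.

Finally suppose $U$ contains no bump of $t$. Then $X^-=A\cup B^-$, where $B^-$ is a subpiece of $B$ with fewer bumps. Since $U\ne(a,b)$, some end of $U$ lies in $(a,b)$ and hence in the support of a bump. The feet of this bump are disjoint from $U$, so the bump contains $U$ and belongs to $X^-$. Therefore $\langle X^-\rangle$ still has the single orbital $(a,b)$, and $X^-$ is good by the second induction. In either case Lemma \ref{Lblock} shows that $X$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tfast}]
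We may assume that $X$ is a system. Regard each generator as a piece whose runs are its feet. These pieces are pairwise disjoint, and are reducible by Lemma \ref{Lsingle}. So $X$ is good by Lemma \ref{Lunion}, and the result follows from Theorem \ref{Tbrin}.
\end{proof}

\section{Examples}

Finite generation is not enough in Theorem \ref{Tfp}. If $t\in\mathcal P$ has a single marked bump and $g\ne1$ is supported in its middle, then $\langle t,g\rangle\cong\mathbb Z\wr\mathbb Z$, which is nonabelian and does not contain $F$.

The theorem also fails for piecewise linear homeomorphisms of the whole line. The maps $x\mapsto x+1$ and $x\mapsto2x$ generate a finitely presented metabelian group which is not abelian.

In Section \ref{Sfast} it was essential that each end of an orbital belongs to only one piece. For an arbitrary generating set, conjugates of two generators can agree near a common end, and we do not know how to carry out the induction of Lemma \ref{Lunion}. Theorems \ref{Tfp} and \ref{Tfast} show that a finitely generated counterexample to Conjecture \ref{Cmain} can be neither of type $\FP_2$ nor a subgroup of a group which has a finite fast generating set and no copy of $F$.

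\begin{thebibliography}{99}

\bibitem{BNS}
R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem{BiS}
R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.

\bibitem{Bleak}
C. Bleak, \emph{A geometric classification of some solvable groups of homeomorphisms}, J. London Math. Soc. (2) \textbf{78} (2008), 352--372.

\bibitem{BBKMZ}
C. Bleak, M. G. Brin, M. Kassabov, J. T. Moore and M. C. B. Zaremsky, \emph{Groups of fast homeomorphisms of the interval and the ping-pong argument}, J. Comb. Algebra \textbf{3} (2019), 1--40.

\bibitem{BBM}
C. Bleak, M. G. Brin and J. T. Moore, \emph{Complexity among the finitely generated subgroups of Thompson's group}, J. Comb. Algebra \textbf{5} (2021), 1--58.

\bibitem{BrinU}
M. G. Brin, \emph{The ubiquity of Thompson's group $F$ in groups of piecewise linear homeomorphisms of the unit interval}, J. London Math. Soc. (2) \textbf{60} (1999), 449--460.

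\bibitem{BrinEA}
M. G. Brin, \emph{Elementary amenable subgroups of R. Thompson's group $F$}, Internat. J. Algebra Comput. \textbf{15} (2005), 619--642.

\bibitem{BS}
M. G. Brin and C. C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. \textbf{79} (1985), 485--498.

\bibitem{CFP}
J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. (2) \textbf{42} (1996), 215--256.

\bibitem{Ghys}
\'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. (2) \textbf{47} (2001), 329--407.

\bibitem{Golan}
G. Golan, \emph{Finiteness properties of closed subgroups of Thompson's group $F$}, arXiv:2609.14702.

\bibitem{Herman}
M. R. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem{Linnell}
P. A. Linnell, \emph{Left ordered groups with no nonabelian free subgroups}, J. Group Theory \textbf{4} (2001), 153--168; arXiv:math/0007087.

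\bibitem{Margulis}
G. Margulis, \emph{Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 669--674.

\bibitem{Sapir}
M. Sapir, \emph{Some group theory problems}, Internat. J. Algebra Comput. \textbf{17} (2007), 1189--1214.

\bibitem{Tait}
W. W. Tait, \emph{Intensional interpretations of functionals of finite type I}, J. Symbolic Logic \textbf{32} (1967), 198--212.

\end{thebibliography}

\end{document}
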